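\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\bV}{{\mathbb V}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\fV}{{\mathfrak V}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Irreducibility of Lattices in Products of Trees is Decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that decides whether a finite square complex covered by a product of two trees has a finite covering which is a product of graphs. This answers a question of Wise and solves the finiteness problem for groups generated by bireversible automata. The algorithm rests on a uniform bound. A reducible cocompact lattice acting on a product of two connected graphs contains a direct product whose index is at most a computable function of the valencies, the number of vertex orbits and the orders of the vertex stabilizers.
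\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite square complex covered by a product of two trees is a small combinatorial object, but its fundamental group can be of very different kinds. It may be \emph{reducible}, that is, the complex may have a finite covering which is a product of graphs. It may be an arithmetic lattice, like the groups of Mozes \cite{mozes}, Stix and Vdovina \cite{stix-vdovina} and Rungtanapirom \cite{rungtanapirom}; the last two papers use such lattices to uniformize fake quadrics. It may also fail to be residually finite \cite{wise}, or be simple \cite{bm}.

\smallskip

The complex in \cite{rungtanapirom} was first found in experiments of Vdovina. The first thing one wants to know about a complex found in this way is whether it is reducible. If it is, a search through the finite coverings will confirm this. No general method was known for confirming that it is not. The question whether an algorithm exists goes back to Wise, see \cite{janzen-wise} and \cite{caprace-survey}. We answer it as follows:

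\begin{thmABC}[see Theorem \ref{thm:algorithm}]\label{thmABC:algorithm}
There is an algorithm which, given a complete square complex $\Sigma$, decides whether $\pi_1(\Sigma)$ is reducible. The same holds for finite cube complexes covered by a product of any number of trees.
\end{thmABC}

No assumption is made on the local permutation groups. The result behind the algorithm does not even need trees. Let $Y_1,Y_2$ be connected graphs of valency at most $n$. We call $\Gamma\leq\Aut(Y_1)\times\Aut(Y_2)$ a \textbf{lattice of size $n$} if it has at most $n$ orbits on the vertices of $Y_1\times Y_2$ and the stabilizers of these vertices have order at most $n$. Every cocompact lattice has size $n$ for some $n$. Put $N_i:=\Gamma\cap\Aut(Y_i)$. The lattice is \textbf{reducible} if $N_1\times N_2$ has finite index in $\Gamma$.

\begin{thmABC}[see Theorem \ref{thm:bound}]\label{thmABC:bound}
There is a computable function $f$ such that every reducible lattice $\Gamma$ of size $n$ has the following properties:
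\begin{enumerate}
\item In the projection of $\Gamma$ to $\Aut(Y_i)$, the vertex stabilizers have order at most $f(n)$.
\item The index of $N_1\times N_2$ in $\Gamma$ is at most $f(n)$.
\end{enumerate}
\end{thmABC}

This applies also to products of buildings, and to products of a tree with a Davis complex as in \cite{amir-lazarovich}. Through the correspondence of Glasner and Mozes \cite{glasner-mozes}, it settles the bireversible case of the finiteness problem for automaton groups from \cite{gns}:

\begin{thmABC}[see Theorem \ref{thm:automata}]\label{thmABC:automata}
It is decidable whether a bireversible automaton generates a finite group. If the automaton has at most $m$ states and at most $m$ letters, and the group is finite, then its order is at most $f(2m)$.
\end{thmABC}

Several sufficient conditions for irreducibility are known. Wise \cite{wise} introduced anti-tori for this purpose, see also \cite{janzen-wise} and \cite{caprace-vast}. For primitive local permutation groups, Burger and Mozes \cite{bm} derived a criterion on balls of small radius from the Thompson--Wielandt theorem. The closest earlier work is that of Caprace \cite{caprace-radius}. He gave a criterion of radius $1$ for lattices that are simply transitive on the vertices and have suitable $2$-transitive local permutation groups. His proof studies the factorization of the finite group $\Gamma/(N_1\times N_2)$ by means of the classification of the finite simple groups. We start from the same factorization.

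\smallskip

For automata, partial tests for finiteness were collected in \cite{aklmp}, and Klimann \cite{klimann} solved the problem for invertible reversible automata with two states or two letters. Several neighbouring problems are undecidable. Among them are the finiteness problem for automaton semigroups \cite{gillibert}, the tiling problem for four-way deterministic tile sets \cite{lukkarila}, and the existence of a non-trivial finite covering of a non-positively curved square complex \cite{bridson-wilton}.

\smallskip

The function $f$ produced by the proof is enormous, so the algorithm is not a practical one. We use the classification of the finite simple groups through the two facts in Lemma \ref{lem:simple}. We do not decide whether an irreducible complex contains an anti-torus, and we say nothing about automata that are not reversible.

\subsection*{Proof of Theorem \ref{thmABC:bound} (sketch)}
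A finite vertex stabilizer in a graph of bounded valency can be arbitrarily large, as the graphs of Praeger and Xu \cite{praeger-xu} show. In those examples the stabilizers need many generators. For a lattice this cannot happen: the stabilizer of a vertex of $Y_1$ acts cocompactly on $Y_2$, so it has a bounded number of generators. It is therefore enough to place it in a fixed locally finite variety of groups.

\smallskip

To do so we take successive normal quotients of $Y_1$, a method from the theory of vertex-transitive graphs, compare \cite{psv}. We run through chief factors of the finite group $Q=\Gamma/(N_1\times N_2)$. There is no bound on their number, but only those that lower a valency matter, and there are at most $n^2$ of these. At each such step we must control the kernel of the action on the quotient graph.

\smallskip

For an abelian chief factor this is a short argument. For a chief factor $S^k$ with $S$ non-abelian simple, the kernel might permute the $k$ factors in long cycles. Here we use the second graph. The factorization of $Q$ forces some vertex stabilizer, for $Y_1$ or for $Y_2$, to meet $S^k$ in a subgroup of order exponential in $k$. By averaging over all orderings of the factors, we deduce that some vertex stabilizer has a short orbit on the set of factors. A short orbit on either side is enough to control the kernel.

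\subsection*{Outline}
Section \ref{sec:graphs} concerns a group acting on a single graph. It contains the three lemmas on kernels and the averaging argument. In Section \ref{sec:lattices} we study the group $Q$ and prove Theorem \ref{thmABC:bound}. The algorithms are given in Section \ref{sec:algorithms}.

\subsection*{Notation and Terminology}
A \textbf{graph} $Y$ consists of a non-empty set $\bV(Y)$ of vertices, a set $\bE(Y)$ of oriented edges, an origin map $o:\bE(Y)\to\bV(Y)$ and an involution $e\mapsto\bar e$ of $\bE(Y)$. Loops, multiple edges and edges with $\bar e=e$ are allowed, so quotients by arbitrary group actions are again graphs. The \textbf{star} of a vertex $v$ is $o^{-1}(v)$, and its cardinality is the \textbf{valency} of $v$. An action is \textbf{faithful} if only the identity fixes all vertices and all edges. The stabilizer of a vertex or oriented edge $x$ in a group $G$ is denoted by $G_x$. Note that $G_e=G_{\bar e}$.

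\smallskip

A \textbf{complete square complex} is a finite connected square complex whose edges are divided into vertical and horizontal ones, such that every link is the complete bipartite graph between the two kinds. Its universal covering is a product of two trees \cite{wise}.

\smallskip

For a finite group $G$ and a prime $\ell$, we write $|G|_\ell$ for the order of a Sylow $\ell$-subgroup. The projections of a direct product $S_1\times\dots\times S_k$ are denoted by $\pi_1,\dots,\pi_k$. We always assume $n\geq2$.

\section{Group actions on graphs}\label{sec:graphs}

Throughout this section, $Y$ is a connected graph of valency at most $n$, and $G$ is a group acting faithfully on $Y$.

\subsection{Stabilizers of balls}

\begin{defi}
For $H\leq G$ and $v\in\bV(Y)$, let $H_v^{[0]}:=H_v$. For $j\geq1$, let $H_v^{[j]}$ be the subgroup of $H_v$ that fixes every edge whose origin is at distance less than $j$ from $v$.
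\end{defi}

The group $H_v^{[j]}$ is the kernel of the action of $H_v$ on the edge paths of length $j$ that start at $v$. Hence $H_v/H_v^{[j]}$ embeds in $\Sym(n^j)$. If $v$ and $w$ are adjacent, then $H_v^{[j+1]}\leq H_w^{[j]}$. If $H_v$ is finite, then $H_v^{[j]}=1$ for large $j$. In that case all prime divisors of $|H_v|$ are at most $n$, because each $H_v^{[j]}/H_v^{[j+1]}$ embeds in a power of $\Sym(n)$.

\begin{lem}\label{lem:constant}
Let $H\leq G$ and $j\geq0$. If $H_v^{[j]}=H_v^{[j+1]}$ for all vertices $v$, then $H_v^{[j]}=1$ for all $v$.
\end{lem}

\begin{proof}
For adjacent $v,w$ we have $H_v^{[j]}=H_v^{[j+1]}\leq H_w^{[j]}$. Since $Y$ is connected, the group $H_v^{[j]}$ does not depend on $v$. It therefore fixes every vertex and every star.
\end{proof}

The next lemma is a commutator argument in the style of Thompson and Wielandt.

\begin{lem}\label{lem:persistence}
Suppose that the vertex stabilizers of $G$ are finite. Let $H\leq G$, and let $\varphi:H\to S$ be a homomorphism to a non-abelian simple group. Then $\varphi(H_v^{[1]})\neq S$ for some vertex $v$.
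\end{lem}

\begin{proof}
Since $S$ is perfect, if two normal subgroups of some subgroup of $H$ both map onto $S$, then so does their commutator, and hence their intersection.

Suppose that $\varphi(H_v^{[1]})=S$ for all $v$. We show by induction on $j\geq1$ that $\varphi(H_v^{[j]})=S$ for all $v$. Let $e$ be an edge from $v$ to $w$. Both $H_v^{[1]}$ and $H_w^{[j]}$ are normal subgroups of $H_e$, so $H_v^{[1]}\cap H_w^{[j]}$ maps onto $S$. As $e$ runs through the star of $v$, these are finitely many normal subgroups of $H_v^{[1]}$, and their intersection is $H_v^{[j+1]}$. This completes the induction. But $H_v^{[j]}=1$ for large $j$, a contradiction.
\end{proof}

\subsection{Locally finite varieties}

\begin{defi}
Let $\fV_b$ be the variety of groups generated by $\Sym(b)$. Let $\fV_b^h$ be the class of groups that have a subnormal series of length at most $h$ with factors in $\fV_b$.
\end{defi}

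The class $\fV_b$ contains all groups of order at most $b$. It is closed under subgroups, quotients and Cartesian products. The class $\fV_b^h$ is closed under subgroups, and it grows with $b$ and $h$.

\begin{lem}\label{lem:variety}
The order of a group in $\fV_b^h$ with $r$ generators is at most a computable function of $b$, $h$ and $r$.
\end{lem}

\begin{proof}
The free group of rank $r$ in $\fV_b$ embeds in the product of $(b!)^r$ copies of $\Sym(b)$. This bounds the top factor of the series. A subgroup of index $i$ in a group with $r$ generators has at most $ir$ generators, so we may apply induction on $h$.
\end{proof}

\subsection{The kernel of a normal quotient}\label{subsec:kernel}

Let $M$ be a normal subgroup of $G$. The quotient $Y/M$ is a connected graph, and the star of the vertex $Mv$ is the set of $M_v$-orbits on the star of $v$. In this subsection, $K$ denotes the kernel of the action of $G$ on $Y/M$. It consists of the elements that preserve every $M$-orbit of vertices and of edges, so
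\begin{equation}\label{eq:K}
K=MK_x\qquad\text{for every vertex or edge } x.
\end{equation}
We have $Y/K=Y/M$. The group $G/K$ acts faithfully on this graph, with vertex stabilizers isomorphic to $G_v/K_v$.

The centralizer $C_K(M)$ acts on each orbit $Mx$ and commutes there with the transitive group $M$. The group it induces on $Mx$ is therefore isomorphic to a subgroup of $N_M(M_x)/M_x$. Since the action on $Y$ is faithful,
\begin{equation}\label{eq:centralizer}
C_K(M)\ \text{lies in the variety generated by } M.
\end{equation}

\begin{lem}\label{lem:shallow}
Suppose that $M_v^{[j]}=1$ for all $v$. Then $K_v\in\fV_b^2$ for all $v$, where $b=n^{j+1}$. If $j=0$, then $K=M$.
\end{lem}

\begin{proof}
By \eqref{eq:K}, the group $MK_v^{[j+1]}$ is normal in $K$, and $K/MK_v^{[j+1]}$ is a quotient of $K_v/K_v^{[j+1]}\in\fV_b$. Hence
\[
H:=\bigcap_{v\in\bV(Y)}MK_v^{[j+1]}
\]
satisfies $K/H\in\fV_b$. Let $g\in H_v^{[j]}$, and write $g=mg'$ with $m\in M$ and $g'\in K_v^{[j+1]}$. Then $m\in M_v^{[j]}=1$, so $g\in H_v^{[j+1]}$. Lemma \ref{lem:constant} gives $H_v^{[j]}=1$. Thus $H_v$ embeds in $\Sym(n^j)$, and $K_v\in\fV_b^2$.

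If $j=0$, then distinct edges in the star of $v$ lie in distinct $M$-orbits. Hence $K_v=K_v^{[1]}$ for all $v$. So $K_v=1$ by Lemma \ref{lem:constant}, and $K=M$ by \eqref{eq:K}.
\end{proof}

\begin{lem}\label{lem:abelian}
Suppose that $G$ is finite, that $M$ is an abelian minimal normal subgroup of exponent $p$, and that $M_v\neq1$ for some vertex $v$. Then $K\in\fV_b^2$, where $b=\max(n,p)$.
\end{lem}

\begin{proof}
Since $M$ is abelian, \eqref{eq:K} shows that $K$ normalizes every $M_x$. So $K$ acts on each of the groups $M_{o(e)}/M_e$, and these have order at most $n$. Let $H$ be the intersection of the kernels of these actions. Then $H$ is normal in $G$, and $K/H\in\fV_n$.

The graph $Y$ is finite. Choose an edge path $e_1,\dots,e_t$ that starts at $v$ and passes through every edge, and put
\[
D_j:=M_v\cap M_{e_1}\cap\dots\cap M_{e_j}.
\]
Then $D_0\neq1$ and $D_t=1$. Let $j$ be the least index with $D_j=1$. The non-trivial group $D_{j-1}$ embeds $K$-equivariantly in $M_{o(e_j)}/M_{e_j}$, so $H$ centralizes it. Therefore $C_M(H)$ is a non-trivial normal subgroup of $G$, and by minimality it equals $M$. Now \eqref{eq:centralizer} gives $H\in\fV_p$.
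\end{proof}

\begin{lem}\label{lem:nonabelian}
Suppose that $G$ is finite and that $M=S_1\times\dots\times S_k$ is a minimal normal subgroup, where the $S_i$ are non-abelian simple of order at most $\sigma$. Assume that one of the following holds:
\begin{enumerate}
\item Some vertex stabilizer has an orbit of size at most $c$ on $\{S_1,\dots,S_k\}$.
\item The normalizer of some $S_i$ in $G$ has at most $c$ orbits on $\bV(Y)$.
\end{enumerate}
Then $K_v\in\fV_b^2$ for all $v$, where $b=n^{c\sigma+1}$.
\end{lem}

\begin{proof}
Assume (1). By \eqref{eq:K}, the group $K$ has an orbit of size at most $c$ on the factors. As $K$ is normal and $G$ is transitive on the factors, all $K$-orbits have the same size. For each orbit, $K$ acts by conjugation on the union of the factors in that orbit, a set with at most $c\sigma$ elements. The common kernel of these actions is $C_K(M)$. Hence $K/C_K(M)\in\fV_{c\sigma}$, while $C_K(M)\in\fV_\sigma$ by \eqref{eq:centralizer}.

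\smallskip

Assume (2), say for $i=1$. The groups $P_v^j:=\pi_1(M_v^{[j]})$ decrease with $j$, and their orders depend only on the orbit of $v$ under the normalizer of $S_1$. The sum of these orders over a set of orbit representatives lies between $1$ and $c\sigma$. So there is a $j$ with $1\leq j\leq c\sigma$ such that $P_v^j=P_v^{j+1}$ for all $v$. For adjacent $v,w$ we obtain $P_v^j\leq P_w^j$, so $P_v^j$ does not depend on $v$. Since $M$ permutes the vertices, $P_v^j$ is normal in $S_1$. It is not $S_1$, by Lemma \ref{lem:persistence}. Thus $\pi_1(M_v^{[j]})=1$ for all $v$. Conjugating by $G$, we get the same for every $\pi_i$. Hence $M_v^{[j]}=1$ for all $v$, and Lemma \ref{lem:shallow} applies.
\end{proof}

\subsection{Stabilizers that meet a product of simple groups}

The following proposition will provide the hypotheses of Lemma \ref{lem:nonabelian}. We use Scott's lemma \cite{scott}. It states that a subgroup of a product of non-abelian simple groups which projects onto every factor is a direct product of \emph{strips}. A strip is a simple subgroup that projects isomorphically onto some of the factors, called its \emph{support}, and trivially onto the others. The supports partition the set of factors.

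\begin{prop}\label{prop:shortorbit}
Suppose that $G$ has finite vertex stabilizers and at most $n$ orbits on $\bV(Y)$. Let $\rho:G\to\bar Q$ be a surjection onto a finite group. Let $M=S_1\times\dots\times S_k$ be a minimal normal subgroup of $\bar Q$, where the $S_i$ are non-abelian simple of order at most $\sigma$. If
\[
|\rho(G_u)\cap M|\geq2^{k/8}\qquad\text{for some vertex } u,
\]
then some vertex stabilizer has an orbit of size at most $16n^4\sigma^2$ on $\{S_1,\dots,S_k\}$.
\end{prop}

\begin{proof}
Put $c:=16n^4\sigma^2$, and suppose that all orbits of all vertex stabilizers on the factors have size greater than $c$. Then all orbits of edge stabilizers have size greater than $c/n$. For a vertex or edge $x$, put $A_x:=\rho(G_x)\cap M$. We have $A_e=A_{\bar e}$ and $[A_{o(e)}:A_e]\leq n$.

\smallskip

\emph{Step 1: An invariant function.} For a linear order $\prec$ on $\{1,\dots,k\}$, define
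\[
A_x^\prec(i):=\pi_i\bigl(\{a\in A_x\mid\pi_j(a)=1\text{ for all }j\prec i\}\bigr)\leq S_i.
\]
Then
\begin{equation}\label{eq:product}
|A_x|=\prod_{i=1}^k|A_x^\prec(i)|.
\end{equation}
Let $\Omega$ be the union of the sets $S_i\setminus\{1\}$. The group $G$ acts on $\Omega$ by conjugation through $\rho$. Choose $\prec$ uniformly at random, and for $s\in S_i\setminus\{1\}$ let $\phi(x,s)$ be the probability that $s\in A_x^\prec(i)$. The function $\phi$ is invariant under the diagonal action of $G$.

\smallskip

\emph{Step 2: The function is nearly constant.} For an edge $e$ we have $A_e^\prec(i)\leq A_{o(e)}^\prec(i)$. By \eqref{eq:product}, for each order $\prec$ the inclusion is strict for at most $n$ indices $i$. Hence
\[
\delta(e,s):=\phi(o(e),s)-\phi(e,s)\geq0\qquad\text{and}\qquad\sum_{s\in\Omega}\delta(e,s)\leq n\sigma.
\]
The function $\delta(e,\cdot)$ is constant on the $G_e$-orbits in $\Omega$, and each of these has more than $c/n$ elements. There are at most $n^2$ orbits of edges. If we sum $\delta$ over the $G$-orbits on $\bE(Y)\times\Omega$, counting each orbit once, the total is therefore at most
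\[
n^2\cdot\frac{n\sigma}{c/n}=\frac1{16\sigma}.
\]

Let $\Omega'$ be a $G$-orbit in $\Omega$, and regard $Y\times\Omega'$ as a disjoint union of copies of $Y$. Its quotient by $G$ is a connected graph on which $\phi$ is defined. Between the two ends of an edge $(e,s)$, the value of $\phi$ changes by at most $\delta(e,s)+\delta(\bar e,s)$. Any two vertices of the quotient are joined by a path without repeated vertices. The edges of such a path and their reverses are pairwise distinct. It follows that
\begin{equation}\label{eq:oscillation}
|\phi(v,s)-\phi(v',s')|\leq\frac1{16\sigma}\qquad\text{for all } v,v'\in\bV(Y)\text{ and } s,s'\in\Omega'.
\end{equation}

\smallskip

\emph{Step 3: Every $A_v$ is a product of short strips.} We have $\log_2m\leq m-1$ for all integers $m\geq1$. Averaging the logarithm of \eqref{eq:product} over $\prec$ therefore gives
\[
\frac k8\leq\log_2|A_u|\leq\sum_{s\in\Omega}\phi(u,s).
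\]
As $|\Omega|\leq k\sigma$, there is an $s_0$ with $\phi(u,s_0)\geq1/(8\sigma)$. Let $\Omega'$ be its orbit. By \eqref{eq:oscillation},
\begin{equation}\label{eq:lower}
\phi(v,s)\geq\frac1{16\sigma}\qquad\text{for all } v\in\bV(Y)\text{ and } s\in\Omega'.
\end{equation}
In particular $\pi_i(A_v)$ contains $\Omega'\cap S_i$. This is a non-empty union of non-trivial conjugacy classes of $S_i$, so $\pi_i(A_v)=S_i$. By Scott's lemma, $A_v$ is a direct product of strips. Now $A_v^\prec(i)$ equals $S_i$ if $i$ comes first in the support that contains it, and is trivial otherwise. So for $s\in S_i\setminus\{1\}$, the number $\phi(v,s)$ is the reciprocal of the size of that support. By \eqref{eq:lower}, every support has size at most $16\sigma$.

\smallskip

\emph{Step 4: A short orbit.} Let $H:=\rho^{-1}(M)$, so that $\rho(H_v)=A_v$. Apply Lemma \ref{lem:persistence} to $\pi_1\circ\rho:H\to S_1$. It gives a vertex $v$ for which $B:=\rho(H_v^{[1]})$ is a proper subgroup of $A_v$. This subgroup is normal in $\rho(G_v)$ and has index at most $n!$ in $A_v$. So $B$ is a product of strips of $A_v$, and the number of strips it omits lies between $1$ and $\log_2n!\leq n^2$. The union of the supports of the omitted strips is a non-empty $G_v$-invariant set of at most $16\sigma n^2\leq c$ factors. This contradicts our assumption.
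\end{proof}

\section{Reducible lattices}\label{sec:lattices}

Let $\Gamma\leq\Aut(Y_1)\times\Aut(Y_2)$ be a lattice of size $n$, and let $G_i\leq\Aut(Y_i)$ be its projections. Thus $G_1=\Gamma/N_2$ and $G_2=\Gamma/N_1$, and $N_i$ is a normal subgroup of $G_i$. We call a quantity \textbf{bounded} if it is at most a computable function of $n$ alone.

\subsection{The finite quotient}

For $v\in\bV(Y_1)$, the group $\Gamma_v$ acts on $Y_2$ with at most $n$ orbits of vertices and with vertex stabilizers of order at most $n$. Choose a connected set of representatives of these orbits. Then $\Gamma_v$ is generated by their stabilizers, together with one element for each edge that starts at a representative. Hence
\begin{equation}\label{eq:generators}
\Gamma_v\ \text{is generated by at most } 2n^2\text{ elements.}
\end{equation}
The same holds with $Y_1$ and $Y_2$ interchanged.

The following lemma is standard, compare \cite{bm} for trees.

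\begin{lem}\label{lem:discrete}
The following are equivalent:
\begin{enumerate}
\item $\Gamma$ is reducible.
\item $G_1$ has finite vertex stabilizers.
\item $G_2$ has finite vertex stabilizers.
\end{enumerate}
\end{lem}

\begin{proof}
The vertex stabilizers of $N_i$ on $Y_i$ have order at most $n$. If $\Gamma$ is reducible, then $N_i$ has finite index in $G_i$. So (1) implies (2) and (3).

Assume (2). Then $N_2$ has finite index in $\Gamma_v$ for $v\in\bV(Y_1)$. So $N_2$ is finitely generated and has finitely many orbits on the vertices and edges of $Y_2$. Let $w\in\bV(Y_2)$. For each $r$, the group $(G_2)_w$ permutes by conjugation the finitely many elements of $N_2$ that move $w$ by distance at most $r$. Hence a subgroup of finite index in $(G_2)_w$ centralizes $N_2$. A further subgroup of finite index also fixes representatives of all $N_2$-orbits, and is therefore trivial. This proves (3). By symmetry, (3) implies (2).

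If (2) and (3) hold, then $N_1\times N_2$ has finitely many orbits on the vertices of $Y_1\times Y_2$. Since $\Gamma$ has finite vertex stabilizers, (1) follows.
\end{proof}

For the rest of this section, $\Gamma$ is reducible. We put
\[
Q:=\Gamma/(N_1\times N_2)=G_1/N_1=G_2/N_2.
\]
For a vertex $x$ of $Y_1$ or $Y_2$, let $U_x\leq Q$ be the image of $\Gamma_x$.

\begin{lem}\label{lem:factorization}
Let $v\in\bV(Y_1)$ and $w\in\bV(Y_2)$. Then $|U_v\cap U_w|\leq n$, and
\[
n!\cdot|Q|=t\cdot|U_v|\cdot|U_w|\qquad\text{for an integer } t\leq n\cdot n!.
\]
In particular, all prime divisors of $|Q|$ are at most $n\cdot n!$.
\end{lem}

\begin{proof}
The group $Q$ acts on $\bV(Y_1/N_1)\times\bV(Y_2/N_2)$ with at most $n$ orbits. The stabilizer of $(N_1v,N_2w)$ is $U_v\cap U_w$. It is the image of $\Gamma_v\cap\Gamma_w$, so its order is at most $n$. Thus $Q/U_v\times Q/U_w$ is a union of $m\leq n$ orbits, whose stabilizers have orders $s_1,\dots,s_m\leq n$. Counting points gives
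\[
|Q|=|U_v|\cdot|U_w|\cdot\sum_{j=1}^m\frac1{s_j}.
\]
Finally, $U_v$ and $U_w$ are quotients of finite vertex stabilizers of $G_1$ and $G_2$, so their prime divisors are at most $n$.
\end{proof}

\subsection{The non-abelian chief factors}

We need two well-known consequences of the classification of the finite simple groups. An explicit form of the first is given in \cite{bgp}.

\begin{lem}\label{lem:simple}
Let $S$ be a non-abelian finite simple group.
\begin{enumerate}
\item $|S|$ is at most a computable function of its largest prime divisor.
\item Some odd prime divides $|S|$ but not $|\Out(S)|$.
\end{enumerate}
\end{lem}

\begin{proof}
For the alternating groups, the sporadic groups and the Tits group, $\Out(S)$ is a $2$-group, and (1) follows from Bertrand's postulate. Let $S$ be of Lie type over the field with $p^a$ elements. Let $e$ be the largest integer such that the $e$-th cyclotomic polynomial occurs in the formula for $|S|$. It is at least $2$ and at least the rank.

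If $ea\geq3$ and $p^{ea}\neq64$, then Zsigmondy's theorem gives a prime $\ell$ dividing $|S|$ modulo which $p$ has order $ea$. As $\ell>ea$ and $p$ divides $|S|$, we get (1). Moreover $\ell\geq5$, and $\ell$ divides neither $a$ nor the order of the group of outer diagonal automorphisms. This gives (2).

In the remaining cases, either $S=\PSL_2(p)$ and we take the prime $p$, or $S$ is one of finitely many groups with $p^{ea}=64$, for each of which $5$ or $7$ will do.
\end{proof}

By Lemmas \ref{lem:factorization} and \ref{lem:simple}, there is a bounded number $\sigma$ such that every composition factor of $Q$, abelian or not, has order at most $\sigma$.

\begin{prop}\label{prop:chief}
There is a bounded number $c$ with the following property. For every non-abelian chief factor $M=S_1\times\dots\times S_k$ of $Q$, there is a vertex $x$ of $Y_1$ or of $Y_2$ such that $\Gamma_x$ has an orbit of size at most $c$ on $\{S_1,\dots,S_k\}$.
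\end{prop}

\begin{proof}
Let $\bar Q$ be the group of automorphisms of $M$ induced by $Q$. We identify $M$ with its group of inner automorphisms. Then $M$ is a minimal normal subgroup of $\bar Q$, and $\bar Q/M$ embeds in $\Out(S_1)\wr\Sym(k)$. Let $\ell$ be an odd prime that divides $|S_1|$ but not $|\Out(S_1)|$. By Legendre's formula for the power of $\ell$ in $k!$,
\begin{equation}\label{eq:legendre}
|M|_\ell\geq\ell^k\qquad\text{and}\qquad|\bar Q/M|_\ell\leq\ell^{k/(\ell-1)}\leq\ell^{k/2}.
\end{equation}

Take $v\in\bV(Y_1)$ and $w\in\bV(Y_2)$. After replacing $w$ by a translate, there is a Sylow $\ell$-subgroup $R$ of $Q$ that contains Sylow $\ell$-subgroups $R_1$ of $U_v$ and $R_2$ of $U_w$. Put $c_0:=n^2\cdot n!$. By Lemma \ref{lem:factorization},
\[
|R_1R_2|\geq|R_1|\cdot|R_2|/n\geq|R|/c_0.
\]
The density of a subset of a finite group does not decrease when we pass to a quotient. So the images in $\bar Q$ satisfy $|\bar R_1|\cdot|\bar R_2|\geq|\bar R|/c_0$. Furthermore,
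\[
|\bar R|=|M|_\ell\cdot|\bar Q/M|_\ell\qquad\text{and}\qquad|\bar R_i|\leq|\bar R_i\cap M|\cdot|\bar Q/M|_\ell.
\]
Together with \eqref{eq:legendre}, this yields
\[
|\bar R_1\cap M|\cdot|\bar R_2\cap M|\geq\frac{|M|_\ell}{c_0\,|\bar Q/M|_\ell}\geq\frac{2^{k/2}}{c_0}.
\]

If $2^{k/4}<c_0$, then $k$ is bounded and any vertex will do. Otherwise $|\bar R_i\cap M|\geq2^{k/8}$ for some $i$. We then apply Proposition \ref{prop:shortorbit} to the action of $G_i$ on $Y_i$ and the surjection $G_i\to Q\to\bar Q$.
\end{proof}

\subsection{The bound}

Call a normal subgroup $L$ of $\Gamma$ \textbf{admissible} if it contains $N_1\times N_2$ and $\Gamma/L$ acts faithfully on $Y_1/L$. Let $D(L)$ be the sum of the valencies of a set of representatives for the $\Gamma$-orbits on $\bV(Y_1/L)$. Then $D(L)\leq n^2$.

\begin{prop}\label{prop:induction}
There is a bounded number $b$ such that, for every admissible $L$, the vertex stabilizers of $\Gamma/L$ on $Y_1/L$ lie in $\fV_b^{2D(L)}$.
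\end{prop}

\begin{proof}
With $c$ from Proposition \ref{prop:chief}, put $b:=n^{nc\sigma+1}$. We use induction on $D(L)$.

Let $L'\geq L$ be a normal subgroup of $\Gamma$ which is maximal subject to $L'/L$ acting freely on $\bV(Y_1/L)$. By the case $j=0$ of Lemma \ref{lem:shallow}, the group $L'$ is admissible. Passing from $L$ to $L'$ changes neither the valencies nor the isomorphism types of the vertex stabilizers. So we may assume that no non-trivial normal subgroup of $G:=\Gamma/L$ acts freely on the vertices of $Y:=Y_1/L$.

If $G$ is trivial, there is nothing to prove. Otherwise let $M$ be a minimal normal subgroup of $G$; it is a chief factor of $Q$. Some $M_v$ is non-trivial. By Lemma \ref{lem:constant}, there is a vertex whose stabilizer in $M$ acts non-trivially on its star. The valency of this vertex drops in $Y/M$. Let $K$ be the kernel of the action of $G$ on $Y/M$. Its preimage $L''$ in $\Gamma$ is admissible, and $D(L'')<D(L)$. By induction,
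\[
G_v/K_v\in\fV_b^{2D(L)-2}\qquad\text{for all } v\in\bV(Y).
\]

It remains to show that $K_v\in\fV_b^2$. If $M$ is abelian, this is Lemma \ref{lem:abelian}. If not, let $x$ be the vertex given by Proposition \ref{prop:chief}.
\begin{itemize}
\item Suppose that $x\in\bV(Y_1)$. The image of $\Gamma_x$ in $G$ is a vertex stabilizer for $Y$, so condition (1) of Lemma \ref{lem:nonabelian} holds with the constant $c$.
\item Suppose that $x\in\bV(Y_2)$. A subgroup of index at most $c$ in $\Gamma_x$ normalizes one of the simple factors of $M$. Since $\Gamma_x$ has at most $n$ orbits on $\bV(Y_1)$, this subgroup has at most $nc$. So condition (2) of Lemma \ref{lem:nonabelian} holds with the constant $nc$.
\end{itemize}
In both cases $K_v\in\fV_b^2$.
\end{proof}

\begin{thm}\label{thm:bound}
There is a computable function $f$ such that, for every reducible lattice of size $n$, the vertex stabilizers of $G_1$ and $G_2$ and the group $Q$ have order at most $f(n)$.
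\end{thm}

\begin{proof}
Consider the normal subgroup $N_1$ of $G_1$. The order of $(N_1)_v^{[j]}$ is at most $n$, it decreases with $j$, and it depends only on the $G_1$-orbit of $v$. So there is a $j\leq n^2$ with $(N_1)_v^{[j]}=(N_1)_v^{[j+1]}$ for all $v$. By Lemma \ref{lem:constant}, these groups are trivial.

Let $K$ be the kernel of the action of $G_1$ on $Y_1/N_1$. By Lemma \ref{lem:shallow}, we have $K_v\in\fV_b^2$ for a bounded $b$. The preimage of $K$ in $\Gamma$ is admissible. After enlarging $b$, Proposition \ref{prop:induction} gives $(G_1)_v/K_v\in\fV_b^{2n^2}$. Therefore
\[
(G_1)_v\in\fV_b^{2n^2+2}.
\]
This group has at most $2n^2$ generators by \eqref{eq:generators}, so its order is bounded by Lemma \ref{lem:variety}. By symmetry, the vertex stabilizers of $G_2$ have bounded order too. Finally, $|Q|\leq n\cdot|U_v|\cdot|U_w|$ by Lemma \ref{lem:factorization}.
\end{proof}

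\begin{rmk}
The classification is needed only if $Q$ is not solvable. The fake quadrics of \cite{stix-vdovina} and \cite{rungtanapirom} come from complexes with one vertex and trees of valency $4$, or with four vertices and trees of valency $3$. For every reducible complex of either shape, the proof of Lemma \ref{lem:factorization} gives $|Q|=m\cdot|U_v|\cdot|U_w|$ with $m\leq4$. So $Q$ is a $\{2,3\}$-group, and it is solvable by Burnside's theorem.
\end{rmk}

\section{The algorithms}\label{sec:algorithms}

\subsection{A criterion of bounded radius}

Let $\Gamma$ be any lattice of size $n$, and write $G$ for its projection to $\Aut(Y_1)$. For $j\geq0$, define
\[
a_j:=\prod_v\,[G_v:G_v^{[j]}],
\]
where $v$ runs through representatives of the $\Gamma$-orbits on $\bV(Y_1)$. Each factor is the order of the permutation group that $\Gamma_v$ induces on the edge paths of length $j$ starting at $v$.

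\begin{cor}\label{cor:radius}
Let $R:=n\lceil\log_2f(n)\rceil$. Then $\Gamma$ is reducible if and only if $a_R=a_{R+1}$.
\end{cor}

\begin{proof}
We have $a_0=1$, and $a_j$ divides $a_{j+1}$. If $a_j=a_{j+1}$ for some $j$, then $G_v^{[j]}=1$ for all $v$ by Lemma \ref{lem:constant}. In that case the sequence is constant from $j$ onwards, and $\Gamma$ is reducible by Lemma \ref{lem:discrete}.

Now suppose that $a_R\neq a_{R+1}$. Then $a_j\neq a_{j+1}$ for all $j\leq R$, so $a_{R+1}\geq2^{R+1}>f(n)^n$. Hence some $G_v$ has more than $f(n)$ elements. By Theorem \ref{thm:bound}, the lattice is not reducible.
\end{proof}

\subsection{Square complexes and cube complexes}

Let $\Sigma$ be a finite cube complex whose universal covering is a product $T_1\times\dots\times T_d$ of locally finite trees, and suppose that $\Gamma=\pi_1(\Sigma)$ preserves the factors. Every edge of $\Sigma$ then has a \emph{direction} in $\{1,\dots,d\}$, which we regard as part of the data. For a non-empty proper subset $I$ of $\{1,\dots,d\}$, let $Y_1$ and $Y_2$ be the $1$-skeleta of $\prod_{i\in I}T_i$ and $\prod_{i\notin I}T_i$. We say that $\Gamma$ \textbf{splits along $I$} if it is reducible as a lattice in $\Aut(Y_1)\times\Aut(Y_2)$. This means that some finite covering of $\Sigma$ is a product of a complex with directions in $I$ and a complex with the other directions. The group $\Gamma$ is \textbf{irreducible} if it splits along no such $I$.

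\begin{thm}\label{thm:algorithm}
There is an algorithm which, given $\Sigma$ and $I$, decides whether $\pi_1(\Sigma)$ splits along $I$. In particular, irreducibility is decidable. A reducible complete square complex with at most $n$ vertices, whose two trees have valency at most $n$, has a covering of degree at most $f(n)$ which is a product of graphs.
\end{thm}

\begin{proof}
The group $\Gamma$ acts freely on the vertices of $Y_1\times Y_2$. It is a lattice of size $n$ as soon as $n$ is at least the number of vertices of $\Sigma$ and the valencies of $Y_1$ and $Y_2$. By Corollary \ref{cor:radius}, it suffices to compute the numbers $a_j$.

Let $Z$ be the subgraph of $\Sigma$ formed by all vertices and by the edges with direction outside $I$. The orbits of $\Gamma$ on $\bV(Y_1)$ correspond to the connected components of $Z$. Choose a vertex $z$ in a component, and a lift of $z$ with first coordinate $v$. The edge paths of length $j$ in $Y_1$ that start at $v$ correspond to the edge paths of length $j$ in $\Sigma$ that start at $z$ and have directions in $I$. The group $\Gamma_v$ is generated by the classes of finitely many loops in $Z$ based at $z$, which can be read off from a spanning tree.

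Such a loop and such a path are two adjacent sides of a unique rectangle tiled by squares of $\Sigma$. The side opposite the path is its image under the loop or its inverse. So we can write down generators for the permutation group that $\Gamma_v$ induces on these paths, and compute its order.

For the last assertion, take the covering that corresponds to $N_1\times N_2$ and apply Theorem \ref{thm:bound}.
\end{proof}

\subsection{Bireversible automata}

An \textbf{automaton} with finite state set $A$ and finite alphabet $X$ is a map $A\times X\to X\times A$, written $(a,x)\mapsto(y,b)$. It is \textbf{bireversible} if each of the four maps that send a transition to $(a,x)$, $(a,y)$, $(b,x)$ or $(b,y)$ is a bijection onto $A\times X$. The states then act as permutations of the words over $X$ by the rule $a(xw)=y\,b(w)$. The group generated by these permutations is the \textbf{group of the automaton}.

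\begin{thm}\label{thm:automata}
Let $|A|,|X|\leq m$. If the group of a bireversible automaton is finite, then its order is at most $f(2m)$. Consequently, the finiteness problem for bireversible automata is decidable.
\end{thm}

\begin{proof}
As in \cite{glasner-mozes}, the presentation complex of
\[
\Gamma:=\bigl\langle A\sqcup X\bigm|ax=yb\ \text{ for every transition }(a,x)\mapsto(y,b)\bigr\rangle
\]
is a complete square complex with one vertex. So $\Gamma$ is a lattice of size $2m$ acting on a product of trees $T_1\times T_2$. The subgroup $H:=\langle A\rangle$ acts simply transitively on $\bV(T_1)$ and is the stabilizer of a vertex of $T_2$. The vertices of $T_2$ are the cosets $wH$, where $w$ is a reduced word over $X\cup X^{-1}$. The group of the automaton is $H/H_0$, where $H_0$ is the subgroup that fixes $wH$ for all positive words $w$.

Suppose that $H/H_0$ is finite. For $h\in H_0$ and $x\in X$, the element $x^{-1}hx$ lies in $H$ and again fixes the cosets of all positive words. Thus $x^{-1}H_0x\leq H_0$. Conjugate subgroups of $\Gamma$ have the same number of orbits on $\bV(T_1)$, and for a subgroup of $H$ this number is its index in $H$. Hence $x^{-1}H_0x=H_0$. As $H_0$ is also normal in $H$, it is normal in $\Gamma$. It fixes a vertex of $T_2$, so it acts trivially on $T_2$.

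Therefore $H/H_0$ is a vertex stabilizer of the projection of $\Gamma$ to $\Aut(T_2)$. By Lemma \ref{lem:discrete}, the lattice is reducible, and $|H/H_0|\leq f(2m)$ by Theorem \ref{thm:bound}.

The word problem in the group of an automaton is solvable. To decide finiteness, list the elements by word length until either no new element appears or more than $f(2m)$ elements have been found.
\end{proof}

\begin{rmk}
An invertible and reversible automaton that is not bireversible generates an infinite group \cite{aklmp}. So Theorem \ref{thm:automata} decides finiteness for all invertible reversible automata.
\end{rmk}

\end{document}
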